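# Non-transitive partially hyperbolic diffeomorphisms in every derived-from-Anosov class on the 3-torus

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ures conjectured that every partially hyperbolic diffeomorphism of $\mathbb T^3$ homotopic to a hyperbolic automorphism is transitive. We show that this fails in every homotopy class that contains such a diffeomorphism. The counterexamples are real-analytic, structurally stable and arbitrarily $C^0$-close to the automorphism, and they have a trapping region.

## 1. Introduction

A diffeomorphism of $\mathbb T^3$ is *partially hyperbolic* if it has a dominated splitting $E^s\oplus E^c\oplus E^u$ into line bundles, with $E^s$ uniformly contracted and $E^u$ uniformly expanded. It is *derived from Anosov* (DA) if it is also homotopic to a hyperbolic matrix $A\in GL(3,\mathbb Z)$. The eigenvalues of $A$ then have distinct moduli [P2]. After passing to inverses if necessary,

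$$|\lambda_s|<1<|\lambda_c|<|\lambda_u|. \tag{1}$$

A *trapping region* is a nonempty open set $U\ne\mathbb T^3$ with $f(\overline U)\subset U$. It rules out both transitivity and chain transitivity.

Ures conjectured that all DA diffeomorphisms are transitive ([U, Question 6.6]; see also [RUY, §1]). Potrie [P1, Question 2] asked for an isotopy class in which partial hyperbolicity forces chain recurrence, and proposed the DA classes as the natural candidates.

### Previous results

- Mañé [M] constructed robustly transitive DA maps that are not Anosov.
- Every DA map has a unique measure of maximal entropy [U, P1], a unique quasi-attractor and a unique quasi-repeller [P1].
- Volume-preserving $C^2$ DA maps are transitive [HU] and ergodic [GS].
- Rodriguez Hertz, Ures and Yang [RUY] proved that a $C^2$ DA map is robustly transitive if $|\det Df|_{E^c\oplus E^u}|>|\lambda_u|$ almost everywhere on every unstable leaf.
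- Crovisier and Potrie [CP, Theorem A] proved that, on a $C^1$-open and dense set of partially hyperbolic maps with one-dimensional center, there is either robust transitivity or a trapping region.

Non-transitive Axiom A examples were known in other homotopy classes [BG, S]. To our knowledge, no non-transitive DA map was known.

### New results

Let $e_c$ be an eigenvector for $\lambda_c$.

**Theorem 1.** *Let $A\in GL(3,\mathbb Z)$ satisfy (1), and let $0<\eta<1$. There is a trigonometric polynomial $\varphi$ with $\|\varphi\|_\infty<\eta$ such that*
$$f(x)=Ax+\varphi(x)e_c$$
*is a diffeomorphism of $\mathbb T^3$ with the following properties.*

1. *It is partially hyperbolic, with $E^c=\mathbb Re_c$ and $1-\eta\le\|Df|_{E^c}\|\le|\lambda_c|+\eta$.*
2. *It has a trapping region $V$.*
3. *The bundle $E^c$ is uniformly contracted on $K=\bigcap_{j\ge0}f^j(\overline V)$ and uniformly expanded on $\Lambda=\bigcap_{j\ge0}f^{-j}(\mathbb T^3\setminus V)$.*
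4. *It satisfies Axiom A and is structurally stable.*

For these maps $|\det Df|_{E^c\oplus E^u}|\ge(1-\eta)|\lambda_u|$. So the threshold $|\lambda_u|$ in [RUY] cannot be replaced by any smaller constant.

**Corollary 2.** *Every diffeomorphism $C^1$-close to $f$ is a DA map that is not chain transitive. Neither of its strong foliations is minimal, and its measure of maximal entropy has nowhere dense support.*

### Conflicting claims

Theorem 1 contradicts two statements in the preprint literature.

The preprint [G] claims that all DA maps are chain transitive. The proof of its Lemma 3.1(6) asserts that a point lying between two points of the quasi-repeller, in one fiber of the semiconjugacy, has a neighborhood covered by nontrivial fibers. This does not allow for a fiber that splits in two as one moves in the strong direction. Such branching is the basis of our construction. The later paper [RUY] treats transitivity as open.

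Corollary D of [CP] also relies on chain transitivity of all DA maps, quoted from a separate work that we have not seen. That corollary is incompatible with Corollary 2. Theorems A–C of [CP] are not affected.

In view of this conflict, we first give a short, complete counterexample for high powers of $A$ (Sections 2 and 3). Section 4 treats every $A$.

### Method

Our examples resemble those of Buzzi and Fisher [BF]. They deform an Anosov map in a way that is $C^0$-small but $C^1$-large, respects the domination, and loses hyperbolicity only weakly and on a sparse set. Measures of large entropy do not concentrate on that set and are unchanged. Meanwhile, new dynamics can be inserted in the fibers of the semiconjugacy.

Their sparse set is a union of small balls. We use instead a thin neighborhood of a branched surface that percolates in the strong unstable direction, and we insert an entire attractor in the fibers.

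We borrow from several classical constructions: Denjoy's and Smale's blow-ups, Williams' branched manifolds, adapted metrics, and the recursive construction of tile boundaries by Dekking, Bedford and Kenyon. Formula (10) has the form of a Sugeno integral.

## 2. A topological criterion

Put $\sigma=|\lambda_s|$, $\mu=|\lambda_c|$ and $\lambda=|\lambda_u|$, so that $\sigma\mu\lambda=1$. We use linear coordinates $(s,c,u)$ in which
$$A(s,c,u)=(\lambda_ss,\lambda_cc,\lambda_uu),\qquad \mathbb T^3=\mathbb R^3/\Gamma .$$
Lines parallel to $e_c=(0,1,0)$ are *center lines*. We identify subsets of $\mathbb T^3$ with their lifts.

The characteristic polynomial of $A$ has no root $\pm1$, so it is irreducible over $\mathbb Q$. Hence the flow along center lines is minimal, and $u(\gamma)\neq0$ for $\gamma\in\Gamma\setminus\{0\}$. After rescaling the coordinates we may assume:

- every closed ball of radius $1$ for the maximum norm meets $\Gamma$;
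- $c(\gamma)\ne\pm u(\gamma)$ for all $\gamma\in\Gamma\setminus\{0\}$.

**Proposition 3.** *Let $X\subset\mathbb R^3$ be closed and $\Gamma$-invariant, with $\emptyset\ne X\ne\mathbb R^3$. Let $G:X\to\mathbb R$ be continuous, and suppose that:*

- *$G-c$ is $\Gamma$-periodic;*
- *$G$ is nondecreasing on the intersection of $X$ with each center line;*
- *$A(s,G(x),u)\in\operatorname{int}X$ for every $x=(s,c,u)\in X$.*

*Then Theorem 1 holds for $A$.*

**Proof.** Let $\mathcal M$ be the set of continuous functions $\Psi:\mathbb R^3\to\mathbb R$ that are nondecreasing in $c$ and have $\Psi-c$ periodic. For $\Psi\in\mathcal M$ put $F_\Psi(x)=A(s,\Psi(x),u)$. If $\Psi$ is strictly increasing in $c$, then $F_\Psi$ induces a homeomorphism of $\mathbb T^3$.

*Step 1: a homeomorphism with a trapping region.* By Tietze's theorem, extend $G$ to a continuous $G_0$ with $G_0-c$ periodic. Put
$$G_m(x)=\min_{t\ge0}\big[G_0(x+te_c)+m\operatorname{dist}(x+te_c,X)\big].$$
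For fixed $m$ only a bounded range of $t$ matters. So $G_m$ is continuous, and $G_m\in\mathcal M$.

For $x\in X$, the sequence $G_m(x)$ is nondecreasing and at most $G(x)$. Its minimizers $t_m$ are bounded, and $\operatorname{dist}(x+t_me_c,X)\to0$. Monotonicity of $G$ then gives $G_m(x)\to G(x)$. By Dini's theorem the convergence is uniform on $X$.

For large $m$, the strictly increasing function $\Psi_0=(1-\frac1m)G_m+\frac cm$ therefore gives a homeomorphism $F=F_{\Psi_0}$ with $F(X)\subset\operatorname{int}X$. Put $U_j=F^j(\operatorname{int}X)$. Then $\overline{U_{j+1}}\subset U_j$ for all $j\in\mathbb Z$.

*Step 2: the semiconjugacy.* Define $T\Psi=\lambda_c^{-1}\Psi\circ F$. This operator is a bijection of $\mathcal M$ and multiplies uniform distances by $1/\mu$. Let $H\in\mathcal M$ be its fixed point. It is the center coordinate of the semiconjugacy from $F$ to $A$.

We write $d\Psi$ for the Stieltjes measure of $\Psi$ on each center line. Center segments in $U_0$ have bounded length, by minimality. If $[x,y]$ is such a segment, then so are its forward images. Hence
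$$\mu^j|H(x)-H(y)|=|H(F^jx)-H(F^jy)|$$
is bounded for $j\geq0$. Thus $dH=0$ on $U_0$.

*Step 3: an adapted center coordinate.* Let $r=1-\eta$. Choose $B\in(1,\mu)$ with $B\mu<\min(\lambda,\mu+\eta)$. Let $\omega\ge0$ be continuous and periodic, with $\{\omega>0\}=U_{-1}\setminus\overline{U_1}$. The function
$$Z(x)=\int_0^\infty\omega(x-te_c)\,e^{H(x-te_c)-H(x)}\,dt$$
is continuous, periodic and nonnegative, and $dZ=\omega\,dc-Z\,dH$. Consequently
$$d(T^jZ)=\nu_j-(Z\circ F^j)\,dH,\qquad \nu_j:=(\omega\circ F^j)\,d(T^jc)\ge0 .$$

Set $\xi_j=(r/\mu)^{|j|}$ for $j\le0$ and $\xi_j=B^{-j}$ for $j\ge0$. For small $\kappa>0$ define
$$\Phi=H+\kappa\sum_{j\in\mathbb Z}\xi_jT^jZ .$$
The series converges uniformly, since $\|T^jZ\|_\infty=\mu^{-j}\|Z\|_\infty$. We have
$$d\Phi=\Big(1-\kappa\sum_j\xi_j\,Z\circ F^j\Big)dH+\kappa\sum_j\xi_j\nu_j .$$
The same formula, with $\xi_{j-1}$ in place of $\xi_j$, gives $d(T\Phi)$. Take $\kappa$ so small that both coefficients of $dH$ lie in $[1/B,1]$. Then $\Phi\in\mathcal M$.

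The ratio $\xi_{j-1}/\xi_j$ equals $r/\mu$ for $j\le0$ and $B$ for $j\ge1$. On $U_0$, the measures $dH$ and $\nu_j$ with $j\ge1$ vanish. Outside $U_{-1}$, the measures $\nu_j$ with $j\le0$ vanish. Therefore

$$\begin{aligned}
&(r/\mu)\,d\Phi\le d(T\Phi)\le B\,d\Phi&&\text{everywhere},\\
&d(T\Phi)=(r/\mu)\,d\Phi&&\text{on }U_0,\\
&d(T\Phi)\ge B^{-1}d\Phi&&\text{outside }U_{-1}.
\end{aligned}\tag{2}$$

Let $\pi(x)=(s,\Phi(x),u)$. This is a proper continuous surjection whose fibers are points or center segments. By (2), $T\Phi=\Psi_1\circ\pi$ for some $\Psi_1\in\mathcal M$ whose difference quotients in $c$ lie in $[r/\mu,B]$. So $F_1=F_{\Psi_1}$ is a homeomorphism, and $F_1\circ\pi=\pi\circ F$.

At a point of $\partial U_j$ we have $\omega\circ F^{-j}>0$. So $\nu_{-j}$ charges every nearby center interval, and the $\pi$-fiber of that point is trivial. Since fibers are connected, $U_j$ is a union of fibers. Thus the sets $V_j=\pi(U_j)$ are nonempty, open and proper. They satisfy $F_1(V_j)=V_{j+1}$ and $\overline{V_j}=\pi(\overline{U_j})\subset V_{j-1}$.

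By (2), $F_1$ multiplies center lengths by factors in $[r,B\mu]$. The factor is $r<1$ on $V_0$, and it is at least $\mu/B>1$ outside $\overline{V_{-1}}$.

*Step 4: smoothing.* Convolve $\Psi_1-c$ with a Fejér kernel of high order, and call the result $\Psi_2-c$. Then $f=F_{\Psi_2}$ has the form $Ax+\varphi(x)e_c$, with $\varphi$ a trigonometric polynomial.

The kernel is a probability density. So the center derivative $\beta=\lambda_c+\partial_c\varphi$ satisfies $r\le|\beta|\le B\mu$, and $f$ is a diffeomorphism. The kernels form an approximate identity, so at high order
$$f(\overline{V_1})\subset V_1,\qquad f^4(\overline{V_{-2}})\subset V_1,\qquad |\beta|<1\text{ on }\overline{V_1},\qquad |\beta|>1\text{ outside }V_{-2}.$$

Replacing $\varphi(x)$ by $\varphi(kx)/k$ lifts $f$ through the covering $x\mapsto kx$. This preserves all these properties, with the $V_j$ replaced by their preimages. Hence we may assume $\|\varphi\|_\infty<\eta$.

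With $V=V_1$ we have $\Lambda\cap V_{-2}=\emptyset$. This proves assertions 2 and 3.

*Step 5: hyperbolicity.* The line fields spanned by $e_u+g_ue_c$ and $e_s+g_se_c$ are $Df$-invariant if
$$g_u\circ f=\frac{\partial_u\varphi+\beta g_u}{\lambda_u},\qquad g_s=\frac{\lambda_s\,g_s\circ f-\partial_s\varphi}{\beta}.$$
We may assume $\eta<1-\sigma$, so that $\sigma<\min|\beta|\le\max|\beta|<\lambda$. Both equations then have continuous solutions, by the contraction principle. In the resulting frame $Df=\operatorname{diag}(\lambda_s,\beta,\lambda_u)$. This proves assertion 1.

The chain recurrent set lies in $K\cup\Lambda$ and is therefore hyperbolic. This implies Axiom A. At a point outside $\Lambda$, the stable manifold is tangent to $E^s\oplus E^c$, and the tangent space of the unstable manifold contains $E^u$. At a point of $\Lambda$, these two manifolds are tangent to $E^s$ and $E^c\oplus E^u$. So strong transversality holds. By Robbin's theorem [R], a $C^2$ Axiom A diffeomorphism with strong transversality is $C^1$-structurally stable. ∎

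## 3. Rounding, and the counterexample for high powers

Let $p^\pm:[-13,13]\to\mathbb R$ be continuous, with $|p^\pm(u)\mp u|\le1$. For $\gamma\in\Gamma$ define the *tent*
$$\tau_\gamma(u)=c(\gamma)+\min(p^+,p^-)(u-u(\gamma)).$$
Let $\Gamma'\subset\Gamma$ be a set containing all $\gamma$ with $|s(\gamma)|\le1$. For a $\frac12$-Lipschitz function $\alpha:\mathbb R\to\mathbb R$, define its *rounding*
$$\rho[\alpha](u)=\max\{\tau_\gamma(u):\ \gamma\in\Gamma',\ |u-u(\gamma)|\le13,\ c(\gamma)\le\alpha(u(\gamma))\}.$$
This value is nondecreasing in $\alpha$. It depends only on the parts of $\alpha$ and $\Gamma'$ lying over $[u-13,u+13]$.

**Lemma 4.** *We have $|\rho[\alpha]-\alpha|\le5$, and every maximizer satisfies $|u-u(\gamma)|\le11$. Near each point, $\rho[\alpha]$ is the maximum of finitely many tents defined on a neighborhood of that point. In particular, it is continuous.*

**Proof.** A lattice point $\gamma$ within distance $1$ of $(0,\alpha(u)-\frac32,u)$ is admissible, and it has $\tau_\gamma(u)\ge\alpha(u)-\frac92$. Every admissible $\gamma$ satisfies
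$$\tau_\gamma(u)\le c(\gamma)+1-|u-u(\gamma)|\le\alpha(u)+1-\tfrac12|u-u(\gamma)|.$$
So only those $\gamma$ with $|u-u(\gamma)|\le11$ and $|c(\gamma)-\alpha(u)|\le6$ compete. We shall only use sets $\Gamma'\subset\{|s|\le3\}$, and we include this in the standing assumptions. The competitors are then locally finite in number, and the lemma follows. ∎

**Proposition 5.** *Theorem 1 holds for $A^n$ whenever $n$ is even and large.*

**Proof.** Keep $\Gamma$ and the coordinates fixed, and rename $A^n$ as $A$. Its eigenvalues $\sigma,\mu,\lambda$ are positive. The numbers $\sigma$, $1/\mu$ and $\theta=\mu/\lambda$ are as small as we wish. Let
$$X^\pm=\{|s|\le13,\ |u|\le13,\ |c\mp u|\le1/\mu\},\qquad X=\Gamma+(X^+\cup X^-).$$
The volume of $X/\Gamma$ is $O(1/\mu)$, so $X\neq\mathbb R^3$. We have $AX=\Gamma+(Y^+\cup Y^-)$, where
$$Y^\pm=\{|s|\le13\sigma,\ |u|\le13\lambda,\ |c\mp\theta u|\le1\}.$$
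We shall move these long, nearly horizontal strips onto zigzags inside $X$. Where two strips cross, they will use the same zigzag.

*The crossings.* Let $\Delta=\{\gamma\in\Gamma:\|A^{-1}\gamma\|_\infty\le27\}$. We have
$$c(\gamma)\pm\theta u(\gamma)=\mu\,(c\pm u)(A^{-1}\gamma),$$
and $c\pm u$ is injective on the fixed finite set $A^{-1}\Delta$. So, for each sign,

$$\text{the numbers }c(\gamma)\pm\theta u(\gamma),\ \gamma\in\Delta,\text{ are pairwise more than }40\text{ apart}.\tag{3}$$

For $\gamma\in\Delta$ put
$$u_\gamma=\frac{c(\gamma)+\theta u(\gamma)}{2\theta},\qquad v_\gamma=u_\gamma-u(\gamma)=\frac{c(\gamma)-\theta u(\gamma)}{2\theta}.$$
In the $(u,c)$-plane, the midlines of $Y^+$ and $\gamma+Y^-$ cross at $u=u_\gamma$.

*The zigzags.* Let $b$ be the odd function equal to $t$ on $[0,2]$, to $4-t$ on $[2,4]$, and to $0$ on $[4,\infty)$. Put
$$\alpha^+(u)=\theta u-\sum_{\gamma\in\Delta}b(\theta(u-u_\gamma)),\qquad \alpha^-(v)=-\theta v+\sum_{\gamma\in\Delta}b(\theta(v-v_\gamma)).$$
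Let $h(v)=s(\gamma)$ if $|\theta(v-v_\gamma)|\le8$ for some $\gamma\in\Delta$, and let $h(v)=0$ otherwise. By (3), $h$ is well defined and $\alpha^\pm$ are $2\theta$-Lipschitz. Also $|h|\le27\sigma\le1$.

Let $P^\pm$ be the rounding of $\alpha^\pm$, using $p^\pm(u)=\pm u$ and the respective sets
$$\Gamma^+=\{\gamma':|s(\gamma')|\le2\},\qquad\Gamma^-=\{\gamma':|s(\gamma')+h(u(\gamma'))|\le2\}.$$
Then $|P^\pm(u)\mp\theta u|\le7$.

Fix $\gamma\in\Delta$. Write $t=\theta(u-u_\gamma)$ and $Q(u)=c(\gamma)+P^-(u-u(\gamma))$. We claim that

$$P^+(u)\ge Q(u)\ \text{ if }t\ge-1,\qquad P^+(u)\le Q(u)\ \text{ if }t\le1.\tag{4}$$

For $|t|\ge7$ this follows from $|P^+-Q-2t|\le14$. For the remaining range, note that $Q$ is the rounding of $\tilde\alpha(u)=c(\gamma)+\alpha^-(u-u(\gamma))$ using the set $\gamma+\Gamma^-$. Over $|t|\le8$ this set agrees with $\Gamma^+$, and $\alpha^+-\tilde\alpha=2(t-b(t))$. The last expression is nonnegative for $t\ge-2$ and nonpositive for $t\le2$. Since $13\theta\le1$, locality and monotonicity of rounding give (4).

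*The map.* On $\gamma+Y^\pm$, for any $\gamma\in\Gamma$, define
$$\hat G(s,c,u)=c(\gamma)+P^\pm(u-u(\gamma)).$$
Let $x,x'$ lie on one center line with $c(x)\le c(x')$, each in one of these strips. We show that the corresponding values satisfy $\hat G(x)\le\hat G(x')$. The case $x=x'$ shows that $\hat G$ is well defined.

If $c(x')-c(x)\ge16$, the inequality follows from $|\hat G-c|\le8$. Otherwise the translation vectors of the two strips differ by some $\gamma$ with
$$|s(\gamma)|\le26\sigma,\qquad |u(\gamma)|\le26\lambda,\qquad |c(\gamma)|\le26\mu+18 .$$
So $\gamma\in\Delta$. There are two cases.

- If the signs agree, then $|c(\gamma)\mp\theta u(\gamma)|\le18$. By (3), $\gamma=0$, and the two values are equal.
- If the signs differ, translate so that the strips are $Y^+$ and $\gamma+Y^-$. They meet our center line in the intervals $\theta u_\gamma+[t-1,t+1]$ and $\theta u_\gamma+[-t-1,-t+1]$. If $x'$ is the point in $Y^+$, then $t\ge-1$. If $x$ is the point in $Y^+$, then $t\le1$. In both cases (4) gives the inequality.

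The strips form a locally finite closed cover of $AX$, so $\hat G$ is continuous. For $(s,c,u)\in Y^\pm$, we have $P^\pm(u)=c(\gamma')-|u-u(\gamma')|$ for some $\gamma'$ with $|s-s(\gamma')|\le4$ and $|u-u(\gamma')|\le11$. Thus $(s,P^\pm(u),u)\in\operatorname{int}X$. Proposition 3 now applies to $G=\mu^{-1}\hat G\circ A$. ∎

This already disproves the conjecture.

## 4. Every homotopy class

Now let $A$ be any matrix satisfying (1). We construct an exactly invariant network that contains many successive iterates of two basic ribbons. We arrange that two ribbons can exchange their center order only after coinciding along an interval.

### 4.1. Ribbons in general position

An *index* is a triple $i=(\gamma,j,\varepsilon)\in\Gamma\times\mathbb Z\times\{\pm\}$. Its *age* is $j(i)=j$. Its *level* $\ell(i)$ is $j$ if $\varepsilon=-$, and $j+\frac12$ if $\varepsilon=+$. Given $S\in[2,3]$ and functions $p^\pm$ on $[-13,13]$, put
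$$I_i=s(\gamma)+\sigma^j[-S,S],\qquad J_i=u(\gamma)+\lambda^j[-13,13],$$
$$p_i(u)=c(\gamma)+\lambda_c^j\,p^\varepsilon\big(\lambda_u^{-j}(u-u(\gamma))\big)\qquad(u\in J_i).$$
The corresponding *ribbon* is $\{(s,p_i(u),u):s\in I_i,\ u\in J_i\}$.

Translations by $\Gamma$ and powers of $A$ permute the ribbons, and they act transitively on the indices of each sign. We call these maps *symmetries*. Let $a_i:\mathbb R\to\mathbb R$ be the affine function obtained in the same way as $p_i$ from $a^\pm(u)=b^\pm\pm u$, where $b^\pm\in(0,\frac12)$.

**Lemma 6 (sparseness).** *One can choose $b^\pm$ so that for every integer $M\ge3$ there is $\zeta>0$ with the following property. Call $i$ close to $(s,c,u)$ if*
$$\operatorname{dist}(s,I_i)\le M\sigma^{j(i)},\qquad u\in J_i,\qquad|c-a_i(u)|\le\zeta\mu^{j(i)}.$$
*Among the indices whose ages lie in $M$ given consecutive integers, at most two are close to a given point. If two are, then they have different levels, and each of them satisfies $\operatorname{dist}(u,\partial J_i)>\zeta\lambda^{j(i)}$.*

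**Proof.** Distinct indices of the same level give distinct parallel lines $a_i$, because $c\pm u$ is injective on $\Gamma$. Different levels give different slopes. We choose $b^\pm$ so that no three lines are concurrent and $a_i(e)\ne a_k(e)$ whenever $i\ne k$ and $e\in\partial J_k$.

Only indices of different levels need attention. There are countably many conditions, and each says that some affine function of $(b^+,b^-)$ is nonzero. It suffices to check that each function is nonconstant. This is immediate for the endpoint conditions and for triples in which both signs occur.

For a triple with a single sign, the coefficient of $b^\varepsilon$ is, up to sign, the determinant with rows $(1,(\lambda_c/\lambda_u)^j,\lambda_c^j)$ for three distinct ages $j$. If it vanished, there would be integers $m>m'>0$ with
$$\frac{\lambda_c^m-1}{\lambda_c^{m'}-1}=\frac{\lambda_u^m-1}{\lambda_u^{m'}-1}=:z .$$
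An element of a cubic field with two equal conjugates is rational. So $t^m-zt^{m'}+z-1$ would have the four real roots $1,\lambda_s,\lambda_c,\lambda_u$. By Descartes' rule, a trinomial has at most four nonzero real roots, and equality here forces $m$ and $m'$ to be even. Then $-1$ is a fifth root, a contradiction.

Now fix $M$. By symmetry, assume that the ages lie in $[0,M)$ and that the point lies in a compact fundamental domain. For $\zeta\le1$ only finitely many indices are involved. If the conclusion failed as $\zeta\to0$, a limit point would contradict the general position just obtained. ∎

**Lemma 7 (nesting).** *There are $S\in[2,3]$ and $j_0\ge1$ with the following property. Suppose that $j=j(i)-j(k)\ge j_0$, that $I_i\cap I_k\neq\emptyset$, and that $|a_i-a_k|\le\mu^{j(i)-j/2}$ at some point of $J_i\cap J_k$. Then $I_i\subset\operatorname{int}I_k$.*

**Proof.** By symmetry, take $i=(0,j,\varepsilon)$ and $k=(\gamma,0,\varepsilon')$. The hypotheses imply
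$$|s(\gamma)|\le6,\qquad|u(\gamma)|\le13\lambda^j+13,\qquad|c(\gamma)-a_i(u(\gamma))|\le\mu^{j/2}+27 .$$
There are $O(\lambda^j\mu^{j/2})$ such lattice points. For each of them, the conclusion can fail only if $\big|S-|s(\gamma)|\big|\le3\sigma^j$. Since $\sigma\lambda=1/\mu$, the bad values of $S$ have total measure $O(\sum_{j\ge j_0}\mu^{-j/2})$. This is less than $1$ for large $j_0$. ∎

Fix $b^\pm$, $S$ and $j_0$, enlarging $j_0$ so that $8\sum_{j\ge j_0}\mu^{-j}<\frac12$. From now on $N$ is a sufficiently large integer, and
$$n=2N,\qquad W=\mu^{N/3},\qquad D=\mu^{N/6}.$$
Let $\mathcal P$ be the complete space of pairs of continuous functions $p^\pm$ on $[-13,13]$ with $\|p^\pm-a^\pm\|_\infty\le W\mu^{-n}$. For such pairs Lemma 4 applies, and

$$|p_k-a_k|\le W\mu^{j(k)-n}\quad\text{for every index }k.\tag{5}$$

We have $W\mu^{-n}\to0$ and $2W\mu^{-n}\le\mu^{-(n+j_0)/2}$. So Lemmas 6 and 7 give the following two facts.

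**(T)** If three distinct indices have intervals $I$ with connected union, and their functions $p$ agree at some point, then two of their ages differ by at least $2j_0$.

**(N)** If $I_i\cap I_k\ne\emptyset$, the functions $p_i$ and $p_k$ agree at some point, and $j_0\le j(i)-j(k)\le n+j_0$, then $I_i\subset\operatorname{int}I_k$.

### 4.2. A fixed point equation

Fix $i=(0,n,\varepsilon)$. A *guide* for $i$ is an index $k$ such that
$$j(k)\ge N,\qquad\ell(k)<\ell(i),\qquad I_k\cap I_i\ne\emptyset,$$
and $|a_k-a_i|\le2W$ somewhere on $J_i\cap J_k$. There are finitely many guides. Order them by a total order $\prec$ in which lower levels come first.

The slopes of $a_i$ and of all these $a_k$ have modulus at most $1$. Since $W^2=o(\mu^N)$, the following holds for each fixed $M$ once $N$ is large:

$$\text{a guide $k$ with $u\in J_k$ and $|a_k(u)-a_i(u)|\le W^2$ is close to }(0,a_i(u),u).\tag{6}$$

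**Weights.** Let $\chi(t)=\max(0,\min(t,1))$. For each guide $k$ define functions on $\mathbb R$ by
$$w_k(u)=\chi\Big(3-\frac{|a_k(u)-a_i(u)|}{W}\Big)\,\chi\Big(\frac{2\operatorname{dist}(u,\mathbb R\setminus J_k)}{D}-1\Big),\qquad C_k=11\,w_k\prod_{l\prec k}(1+w_l).$$
Each $w_k$ is $4/D$-Lipschitz. By telescoping,

$$w_k(u)=1\quad\Longrightarrow\quad C_k(u)=11+\sum_{l\prec k}C_l(u).\tag{7}$$

Let $m$ be the largest number of $w_k$ that are nonzero at one point. By (6) and Lemma 6, $m\le2\lceil(N+1)/M\rceil$ for each fixed $M$ and all large $N$. Hence $m=o(N)$.

A sum of some of the $C_k$ is at most $11\cdot2^m$ and has Lipschitz constant at most $44m^22^m/D$. So for large $N$,

$$\text{every such sum is at most }D-5\text{ and is }\tfrac14\text{-Lipschitz}.\tag{8}$$

**Avoiding the ends of guides.** Call a pair $(k,e)$ *dangerous* if $k$ is a guide, $e\in\partial J_k$, and some $u\in J_i\cap J_k$ satisfies $|u-e|\le D$ and $|a_k(u)-a_i(u)|\le2W$. In that case $|a_k(e)-a_i(e)|\le3W$. Also $n-j(k)\ge j_0$, by the endpoint clause of Lemma 6.

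An interval of length $W^2/4$ contains at most one dangerous left end of each level. Indeed, if there were two, then (6) would apply to both guides at the later end, contradicting Lemma 6. The same holds for right ends. So such an interval contains at most four dangerous ends of each age, and at most $4(N+1)$ in total.

Sort the dangerous ends, and split the list into clusters at the gaps longer than $10W$. Since $40(N+1)W\le W^2/4$, each cluster has at most $4(N+1)$ members and has diameter at most $W^2/4$. For each cluster choose $o\in[-W/2,W/2]$ such that

$$|a_i(e)+o-a_k(e)|>3D+W\mu^{j(k)-n}\quad\text{for all }(k,e)\text{ in the cluster}.\tag{9}$$

This is possible because the excluded values have total length at most
$$24(N+1)D+8W\sum_{j\ge j_0}\mu^{-j}<W.$$

Let $\alpha-a_i$ equal $o$ on the closed $D$-neighborhood of the convex hull of each cluster. Extend it affinely between these neighborhoods, and by constants beyond them. If there is no cluster, take $\alpha=a_i$. Then $|\alpha-a_i|\le W/2$, and $\alpha$ is $\frac14$-Lipschitz.

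The guides, the weights and $\alpha$ do not depend on $p^\pm$.

**The equation.** Let $p^\pm\in\mathcal P$, and round using $\Gamma'=\{\gamma:|s(\gamma)|\le1\}$. For a set $E$ of guides put $y_E=\rho[\alpha+\sum_{k\in E}C_k]$. For $u\in J_i$ define

$$\hat p_i(u)=\max_E\ \min\big(\{y_E(u)\}\cup\{p_k(u):k\in E\}\big),\tag{10}$$

where $E$ ranges over all sets of guides $k$ with $u\in J_k$, including the empty set.

If $u$ is near an endpoint of $J_k$, then $C_k$ vanishes on $[u-13,u+13]$. So $y_{E\cup\{k\}}(u)=y_E(u)$, and the guide $k$ can be dropped from (10).

It follows that near any $u_0\in J_i$, the function $\hat p_i$ is a fixed finite max–min combination of functions $p_l$ with $u_0\in\operatorname{int}J_l$. We call these indices $l$ the *ingredients* at $u_0$. Each ingredient is either a guide, or has age $0$ and satisfies $I_l\supset[-1,1]$. In particular $\hat p_i$ is continuous.

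By Lemma 4 and (8), $|\hat p_i-\alpha|\le D$. Hence $|\hat p_i-a_i|\le W$. So replacing $p^\varepsilon(u)$ by $\lambda_c^{-n}\hat p_i(\lambda_u^nu)$, for both signs, defines a self-map of $\mathcal P$.

Use the norm $\max(\|p^-\|_\infty,\mu^{-1/2}\|p^+\|_\infty)$. A change of norm $\delta$ changes each $p_l$ by at most $\mu^{\ell(l)}\delta$. Every index used in (10) has level at most $\ell(i)-\frac12$. So the self-map is a contraction with ratio $\mu^{-1/2}$.

From now on $p^\pm$ is its fixed point, so that $p_i=\hat p_i$. We shall need one consequence of (9):

$$\text{if $k$ is a guide and }p_i(u)=p_k(u),\text{ then }w_k(u)=1.\tag{11}$$

Indeed, (5) gives $|a_i(u)-a_k(u)|\le2W$. If $u$ were within $D$ of some $e\in\partial J_k$, then $(k,e)$ would be dangerous. Then (9) would give $|\alpha(u)-a_k(u)|>D+W\mu^{j(k)-n}$. This contradicts (5) and $|p_i-\alpha|\le D$.

### 4.3. Local order and invariance

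Call two functions *comparable at $u_0$* if one is at most the other on a neighborhood of $u_0$ in their common domain. If several functions are each comparable with $p$ at $u_0$, then so is any max–min combination of them.

**Lemma 8.** *If $I_i\cap I_k\neq\emptyset$ and $|j(i)-j(k)|\le n+j_0$, then $p_i$ and $p_k$ are comparable at every $u_0\in J_i\cap J_k$.*

**Proof.** We may assume that $p_i(u_0)=p_k(u_0)$ and that $d=\ell(i)-\ell(k)\ge0$. We use induction on the integer $2d$. If $d=0$, then $i=k$ by Lemma 6 and (5). Suppose $d>0$, and normalize so that $i=(0,n,\varepsilon)$.

First let $l\ne k$ be an ingredient at $u_0$ that is a guide and has $\ell(l)\ge\ell(k)$. We claim that $p_l$ and $p_k$ are comparable at $u_0$. This is clear if their values at $u_0$ differ. If the values agree, then (T) and (N) give $I_i\subset I_k$. So $I_l$ meets $I_k$, and the induction hypothesis applies.

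*Case 1: $j(k)<N$.* The claim covers every ingredient that is a guide. An ingredient $l$ of age $0$ has $I_l\supset I_i$ and $|\ell(l)-\ell(k)|<d$, so the induction hypothesis covers it too. Thus every ingredient is comparable with $p_k$, and hence so is $p_i$.

*Case 2: $j(k)\ge N$.* Then $k$ is a guide, and $w_k(u_0)=1$ by (11). Let $E_0$ consist of $k$ and of those guides $l\succ k$ that are ingredients and satisfy $p_l\ge p_k$ near $u_0$.

If $y_{E_0}(u_0)>p_k(u_0)$, then the term of (10) indexed by $E_0$ equals $p_k$ near $u_0$. So $p_i\ge p_k$ there.

Suppose instead that $y_{E_0}(u_0)\le p_k(u_0)$. We show that every term of (10) is at most $p_k$ near $u_0$. This is clear if $E$ contains $k$. By the claim, it also holds if $E$ contains an ingredient $l\succ k$ outside $E_0$. For every other $E$, (7) gives
$$\sum_{l\in E}C_l(u_0)\le\sum_{l\in E_0}C_l(u_0)-11 .$$
By Lemma 4, $y_E(u_0)\le y_{E_0}(u_0)-1<p_k(u_0)$, and the strict inequality persists nearby. Thus $p_i\le p_k$ near $u_0$. ∎

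**Lemma 9.** *Let $j(i)=n$ and $u_0\in J_i$. There is an index $l$ with $-j_0\le j(l)<n$ such that $I_i\subset\operatorname{int}I_l$, $u_0\in\operatorname{int}J_l$, and $p_i=p_l$ near $u_0$.*

**Proof.** Normalize $i$ as before. Consider the ingredients at $u_0$ whose value there is $p_i(u_0)$. Their intervals $I_l$ meet pairwise. Indeed, all of them meet $I_i$; those of age $0$ contain $I_i$; and of any two guides, one contains $I_i$, by (T) and (N).

By Lemma 8 their functions are totally ordered near $u_0$. The other ingredients stay strictly above or below them. So $p_i$ coincides near $u_0$ with a single ingredient $p_l$.

If $l$ has age $0$, we are done. If $n-j(l)\ge j_0$, we are done by (N). Otherwise apply the same argument to $l$, using a symmetry. This gives an ingredient $l'$ of $l$ with $p_{l'}=p_l$ near $u_0$. There are two possibilities.

- If $j(l')=j(l)-n$, then $-j_0<j(l')\le0$. The interval $I_{l'}$ contains the interval of radius $1$ about the center of $I_l$. So it contains $I_i$ in its interior.
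- If $l'$ is a guide for $l$, then (T) applied to $i,l,l'$ gives $n-j(l')\ge2j_0$. Hence $j(l)-j(l')\ge j_0$, and (N) gives $I_l\subset I_{l'}$. So $I_{l'}$ meets $I_i$, and (N) gives $I_i\subset\operatorname{int}I_{l'}$.

In both cases $l'$ is the required index. ∎

### 4.4. Proof of Theorem 1

Let $\mathcal F$ be the set of indices with ages in $[-j_0,n-1]$. It is finite modulo $\Gamma$. For $i\in\mathcal F$, let $Q_i$ be the rectangle $I_i\times J_i$ shrunk about its center by a factor $\kappa_{j(i)}$. Here $\kappa_{-j_0}<\dots<\kappa_{n-1}<1$ are all close to $1$.

There is $\delta>0$ such that, for every $i\in\mathcal F$ and $(s,u)\in Q_i$, we have $[u-\delta,u+\delta]\subset J_i$ and the following two properties.

**(O)** If $k\in\mathcal F$ and $(s,u)\in Q_k$, then $p_i\le p_k$ throughout $[u-\delta,u+\delta]$, or $p_i\ge p_k$ throughout it.

**(I)** There is $k\in\mathcal F$ with $(\lambda_ss,\lambda_uu)\in\operatorname{int}Q_k$ and $p_k(\lambda_uv)=\lambda_cp_i(v)$ for $|v-u|\le\delta$.

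Property (O) follows from Lemma 8 and compactness, since only finitely many pairs of these ribbons intersect, modulo $\Gamma$. For (I) with $j(i)<n-1$, take the image of $i$ under $A$. For $j(i)=n-1$, apply Lemma 9 to that image and pass to a finite cover. The cover survives the shrinking when the $\kappa_j$ are close enough to $1$.

Let $q_i(u)$ be the mean of $p_i$ over $[u-\delta,u+\delta]$. Let $q_i^*(u)$ be its mean over the smaller interval $[u-\delta/\lambda,u+\delta/\lambda]$. We claim that for all small $\epsilon>0$ and all $(s,u)\in Q_i\cap Q_k$,

$$q_i(u)\le q_k(u)+2\epsilon\quad\Longrightarrow\quad q_i^*(u)\le q_k^*(u).\tag{12}$$

Suppose that (12) fails at points $u_m$, with $\epsilon_m\to0$. By (O), $p_i\ge p_k$ on $[u_m-\delta,u_m+\delta]$. So $0\le q_i(u_m)-q_k(u_m)\le2\epsilon_m$. After translating and passing to a subsequence, the pair $i,k$ is fixed and $u_m\to u$.

In the limit, $p_i\ge p_k$ on $[u-\delta,u+\delta]$ and the two means agree. So $p_i=p_k$ on that interval. Since $\lambda>1$, this gives $q_i^*(u_m)=q_k^*(u_m)$ for large $m$, a contradiction.

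Now let
$$X=\bigcup_{i\in\mathcal F}\{(s,c,u):(s,u)\in Q_i,\ |c-q_i(u)|\le\epsilon\},$$
and put $G(s,c,u)=q_i^*(u)$ on the $i$-th piece. The volume of $X/\Gamma$ is $O(\epsilon)$, so $X\neq\mathbb R^3$ for small $\epsilon$.

By (12), $G$ is well defined and nondecreasing along center lines. It is continuous, because the pieces form a locally finite closed cover. The function $G-c$ is periodic. Finally, with $k$ as in (I), we have $\lambda_cq_i^*(u)=q_k(\lambda_uu)$. Therefore
$$A(s,G(s,c,u),u)=(\lambda_ss,\ q_k(\lambda_uu),\ \lambda_uu)\in\operatorname{int}X .$$
Proposition 3 completes the proof. ∎

## 5. Proof of Corollary 2

Partial hyperbolicity and the trapping region persist under $C^1$-small perturbations. The associated attracting set is a nonempty proper compact union of strong unstable leaves. The repelling set is such a union of strong stable leaves. So neither strong foliation is minimal.

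By structural stability, it suffices to prove the last assertion for $f$ itself. The set $\Lambda$ contains no center segment, because the iterates of such a segment would become arbitrarily long and would meet $V$. Hence $\Lambda$ is nowhere dense.

Every ergodic measure is carried by $K$ or by $\Lambda$. On $K$ the only positive Lyapunov exponent is $\log\lambda$, so Ruelle's inequality bounds the entropy by $\log\lambda$. Since $A$ is a topological factor of $f$, we have $h_{\rm top}(f)\ge\log(\lambda\mu)>\log\lambda$. So the measure of maximal entropy is carried by $\Lambda$. ∎

**Remark.** Viana and Yang [VY, Theorem 3.6] proved that, for a DA map satisfying (1), the semiconjugacy gives a bijection between its ergodic measures of entropy greater than $\log\lambda$ and those of $A$. They also proved that its fibers are trivial almost everywhere for each such measure. Our examples are therefore entropy-conjugate to $A$ in the sense of [BF], although an open and dense set of orbits converges to an attracting set that carries none of these measures.

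## References

[BF] J. Buzzi, T. Fisher, *Entropic stability beyond partial hyperbolicity*, J. Mod. Dyn. 7 (2013).

[BG] C. Bonatti, N. Guelman, *Axiom A diffeomorphisms derived from Anosov flows*, J. Mod. Dyn. 4 (2010), 1–63.

[CP] S. Crovisier, R. Potrie, *Robust transitivity versus trapping regions for partially hyperbolic diffeomorphisms*, arXiv:2607.04496.

[G] S. Gan, *Chain-transitivity of partially hyperbolic diffeomorphisms on $\mathbb T^3$ isotopic to Anosov*, arXiv:1408.6363.

[GS] S. Gan, Y. Shi, *Rigidity of center Lyapunov exponents and su-integrability*, Comment. Math. Helv. 95 (2020).

[HU] A. Hammerlindl, R. Ures, *Ergodicity and partial hyperbolicity on the 3-torus*, arXiv:1208.5660.

[M] R. Mañé, *Contributions to the stability conjecture*, Topology 17 (1978), 383–396.

[P1] R. Potrie, *A few remarks on partially hyperbolic diffeomorphisms of $\mathbb T^3$ isotopic to Anosov*, arXiv:1310.5918.

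[P2] R. Potrie, *Partial hyperbolicity and foliations in $\mathbb T^3$*, J. Mod. Dyn. 9 (2015), 81–121.

[R] J. Robbin, *A structural stability theorem*, Ann. of Math. 94 (1971).

[RUY] J. Rodriguez Hertz, R. Ures, J. Yang, *Robust minimality of strong foliations for DA diffeomorphisms: cu-volume expansion and new examples*, arXiv:1912.05786.

[S] Y. Shi, *Partially hyperbolic diffeomorphisms on Heisenberg nilmanifolds and holonomy maps*, C. R. Math. Acad. Sci. Paris 352 (2014).

[U] R. Ures, *Intrinsic ergodicity of partially hyperbolic diffeomorphisms with a hyperbolic linear part*, Proc. Amer. Math. Soc. 140 (2012), 1973–1985.

[VY] M. Viana, J. Yang, *Measure-theoretical properties of center foliations*, Contemp. Math. 692 (2017).
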